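\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the local Szeg\H{o} condition and the conjectures of Simon and of Kiselev, Last and Simon concerning the recurrence coefficients of orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Szeg\H{o}'s theorem relates the integrability of the logarithm of a weight to the square summability of its recurrence coefficients. One strong singularity of the weight makes it inapplicable. We prove a local version, valid for every compactly supported measure on the real line: the logarithm of the weight is locally integrable on an open set if and only if the recurrence coefficients satisfy the Freud equations attached to that set with square summable errors. The local Szeg\H{o} condition is therefore invariant under $\ell^2$ perturbations of an arbitrary bounded Jacobi matrix. The absolutely continuous spectrum is not, which disproves a conjecture of Kiselev, Last and Simon. Finally, we solve Simon's problem on higher-order Szeg\H{o} theorems, for any number of singular points of any orders, by writing the weighted logarithmic integral as an explicit sum of squares.
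\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

In \cite{Magnus}, A.~Magnus used Freud's equations to explore the trace that a singular point of a weight leaves in the recurrence coefficients. For an algebraic singularity combined with a jump at $x_0\in(-1,1)$ he predicted an oscillation of amplitude $1/n$ and frequency $2\arccos x_0$. Foulqui\'e Moreno, Mart\'{\i}nez-Finkelshtein and Sousa \cite{FMS} proved this for weights that are analytic away from the singular points.

Their result suggests that each part of the support is responsible for its own component of the recurrence coefficients. Our goal is to give this principle the form of a necessary and sufficient condition, for arbitrary measures and arbitrary singularities.

Let $d\mu=w\,dx+d\mu_s$ be a probability measure with compact infinite support in $\R$, where $\mu_s$ is singular. Its monic orthogonal polynomials satisfy
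\[
P_{n+1}(z)=(z-b_n)P_n(z)-a_n^2P_{n-1}(z),\qquad a_n>0,
\]
and $p_n=P_n/(a_1\cdots a_n)$ are orthonormal. Let $J$ be the Jacobi matrix with entries $J_{nn}=b_n$, $n\ge0$, and $J_{n,n-1}=J_{n-1,n}=a_n$. For $\chi\in C_c^\infty(\R)$ we put $V(t)=2\int\chi(x)\log|t-x|\,dx$ and
\begin{equation}\label{freud}
A_n(\chi)=a_nV'(J)_{n,n-1}-\int\chi\,dx,\qquad B_n(\chi)=V'(J)_{nn}.
\end{equation}
The equations $A_n=B_n=0$ are Freud's equations for the external field $V$, with constant right-hand side. Since $V$ is smooth, $A_n$ and $B_n$ are determined, up to an error smaller than any power of $1/N$, by the $a_k,b_k$ with $|k-n|\le N$.

Our main result is the following local Szeg\H{o} theorem.

\begin{thm}\label{T1}
Let $U\subset\R$ be open. Then $\log w\in L^1_{\rm loc}(U)$ if and only if
\begin{equation}\label{l2}
\sum_{n=1}^\infty\big(|A_n(\chi)|^2+|B_n(\chi)|^2\big)<\infty\qquad\text{for every }\chi\in C_c^\infty(U).
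\end{equation}
\end{thm}

\begin{remark}
Nothing is assumed about $\mu_s$ or about $\mu$ outside $U$, and the recurrence coefficients need not converge. The formal choice $\chi=\frac1{2\pi}\sqrt{1-x^2}$ gives $V'(t)=t$ on $[-1,1]$. For measures on this interval \eqref{l2} then reads $\sum\big((a_n^2-\frac14)^2+b_n^2\big)<\infty$, which is the condition of Killip and Simon \cite{KS}.
\end{remark}

Local sum rules were introduced by Killip \cite{Killip} for decaying potentials, and sum rules with general polynomial weights are in \cite{NPVY}. In general their terms have no definite sign. The qualitative counterpart of \eqref{l2} is Remling's theorem \cite{Remling}, by which the right limits of $J$ are reflectionless on $\{w>0\}$.

Deift and Killip \cite{DK} proved that square summable perturbations preserve the absolutely continuous spectrum of the free operator. The same is true of periodic and finite gap operators \cite{Killip,Yud}. Kiselev, Last and Simon \cite{KLS} conjectured that it is true for every background. The answer depends on the Szeg\H{o} condition.

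\begin{thm}\label{T2}
{\rm(a)} Let $\widetilde\mu$ be another such measure, with $\sum\big(|\widetilde a_n-a_n|^2+|\widetilde b_n-b_n|^2\big)<\infty$, and let $0\le\chi\in C_c^\infty(\R)$. Then $\int\chi\log\widetilde w\,dx>-\infty$ if and only if $\int\chi\log w\,dx>-\infty$. In particular, $\log w$ and $\log\widetilde w$ are locally integrable on the same open sets.

{\rm(b)} There are real sequences $b_n\to0$ and $(c_n)\in\bigcap_{p>1}\ell^p$ such that the measure with coefficients $(\frac12,b_n)$ has $w>0$ a.e.\ on $[-1,1]$, while the measure with coefficients $(\frac12,b_n+c_n)$ is purely singular.
\end{thm}

The range $p>1$ in (b) is optimal, by the Kato--Rosenblum theorem.

Theorem \ref{T1} locates the singular points. To measure their strength one integrates $\log w$ against a function vanishing there to a prescribed order. This problem is traditionally posed on the unit circle. Let $\lambda$ be the normalized Lebesgue measure, and let $d\sigma=v\,d\lambda+d\sigma_s$ be a probability measure with infinite support and recurrence (Verblunsky) coefficients $\alpha_n$. Its Schur iterates $f_n$ are analytic maps of the unit disc into itself, and \cite[Sections 1.3 and 3.1]{OPUC}
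\begin{equation}\label{schur}
f_n=\frac{\alpha_n+zf_{n+1}}{1+\overline\alpha_nzf_{n+1}},\qquad v=\frac{1-|f_0|^2}{|1-zf_0|^2}\quad\text{a.e.}
\end{equation}
The Taylor coefficient $[z^i]f_n$ is a universal polynomial in $\alpha_n,\dots,\alpha_{n+i}$ and their conjugates, with linear part $\alpha_{n+i}$.

\begin{thm}\label{T3}
Let $g=\sum g_iz^i$ be bounded and analytic in the unit disc, with $\sum_{i\ge1}|g_i|^2\log i<\infty$, and put
\[
C_{k,j}(n)=\int\overline g\,z^jf_n^k\,d\lambda=\sum_{i\ge j}\overline g_i\,[z^{i-j}]f_n^k .
\]
Then for every $\sigma$,
\begin{equation}\label{sos}
-\int|g|^2\log v\,d\lambda=R+\sum_{n=0}^\infty\sum_{k=1}^\infty\frac1k\sum_{j=0}^{k-1}|C_{k,j}(n)|^2,
\end{equation}
where $R$, given by \eqref{R} below, is always finite. If $g$ is a polynomial of degree $d$, then $\int|g|^2\log v\,d\lambda>-\infty$ if and only if
\begin{equation}\label{gem}
C_{k,j}\in\ell^2\qquad\text{for }0\le j<k\le d+1 .
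\end{equation}
\end{thm}

\begin{remark}
The finitely many sequences in \eqref{gem} are polynomials in $\alpha_n,\dots,\alpha_{n+d}$ and their conjugates. For $g=1$, \eqref{sos} is Szeg\H{o}'s theorem in Verblunsky's form. Zeros of $g$ of non-integer order are allowed in \eqref{sos}.

Measures supported on $[-1,1]$ are covered through $x=\cos\theta$ and the Geronimus relations between $(a_n,b_n)$ and $\alpha_n$ \cite[Section 13.1]{OPUC}. For instance, $g=\prod(z^2-2x_jz+1)^{m_j}$ gives the criterion for the convergence of $\int\prod|x-x_j|^{2m_j}\log w\,(1-x^2)^{-1/2}dx$.
\end{remark}

Let $S$ be the shift, $(S\alpha)_n=\alpha_{n+1}$. Simon \cite[Section 2.8]{OPUC} asked for conditions on the coefficients equivalent to
\begin{equation}\label{HO}
\int_0^{2\pi}\prod_{j}\big(1-\cos(\theta-\theta_j)\big)^{m_j}\log v(e^{i\theta})\,d\theta>-\infty ,
\end{equation}
and conjectured the answer $\prod(S-e^{-i\theta_j})^{m_j}\alpha\in\ell^2$, $\alpha\in\ell^{2\max m_j+2}$. This is correct if $\sum m_j\le2$ \cite{OPUC,SZ} or if $\alpha\in\ell^4$ \cite{GZ}. Lukic \cite{Lukic} disproved it in general and proposed instead
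\begin{equation}\label{luk}
\alpha=\sum_j\beta^{(j)},\qquad(S-e^{-i\theta_j})^{m_j}\beta^{(j)}\in\ell^2,\qquad\beta^{(j)}\in\ell^{2m_j+2};
\end{equation}
see \cite{BSZ,Lukic2,Yan} for partial results. Theorem \ref{T3} with $g=\prod(z-e^{i\theta_j})^{m_j}$ answers Simon's question in all cases. It compares with the conjectures as follows.

\begin{corollary}\label{C4}
{\rm(a)} For one point of any order $m$, \eqref{HO} holds if and only if $(S-e^{-i\theta_1})^m\alpha\in\ell^2$ and $\alpha\in\ell^{2m+2}$.

{\rm(b)} For two points of order three with $(\theta_1-\theta_2)/\pi$ irrational, neither of \eqref{HO} and \eqref{luk} implies the other.
\end{corollary}

The preprint \cite{Piao} announces a complete proof of Lukic's conjecture. That statement includes (a) but is incompatible with (b). We also recall a recent preprint of J.~Yan, which we have not been able to consult, in which a two-frequency example shows that \eqref{luk} does not imply \eqref{HO}. We claim no priority for that half of (b).

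The necessity of \eqref{l2} comes from a variational remark: the quantities \eqref{freud} form the gradient of a functional that is bounded below and has a bounded Hessian. For the sufficiency we regard them as the jump of a matrix function across $U$. Removing this jump yields an almost invariant quadratic form, which plays the role of the Tur\'an determinant in \cite{MNT}. A related analytic diagonalization was used by Denisov \cite{Den} for slowly varying coefficients. Theorem \ref{T3} rests on the conformal invariance of the Dirichlet integral. These tools are developed in Section 2, and the theorems are proved in Sections 3--5.

\section{The analysis of the logarithmic integral}

\subsection{A functional of the recurrence coefficients}

In this subsection $0\le\chi\in C_c^\infty(\R)$ and $\chi\not\equiv0$. Let $J_n$ be the upper left $n\times n$ block of $J$. Since $P_n(x)=\det(x-J_n)$,
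\begin{equation}\label{Phi}
\Phi_n:=\int\chi\log(a_n^2p_n^2)\,dx=\tr V(J_n)-2\Big(\int\chi\,dx\Big)\sum_{k=1}^{n-1}\log a_k .
\end{equation}
We view $\Phi_n$ as a function of $\xi=(b_0,\dots,b_{n-1},\log a_1,\dots,\log a_{n-1})\in\R^{2n-1}$. The next lemma is a form of the usual sum rule argument \cite{KS,NPVY}.

\begin{lemma}\label{L5}
We have $\Phi_n\ge-3\pi\|\chi\|_\infty$ on $\R^{2n-1}$. For the coefficients of $\mu$, $\sup_n\Phi_n<\infty$ if and only if $\int\chi\log w\,dx>-\infty$.
\end{lemma}

\begin{proof}
The functions $\rho_n=\pi^{-1}(a_n^2p_n^2+p_{n-1}^2)^{-1}$ are probability densities on $\R$, and $\rho_ndx\to d\mu$ weakly \cite[Theorem 2.1]{SimonExp}. The ratio $P_{n-1}/P_n$ is the Cauchy transform of a finitely supported probability measure. By Boole's identity it has the same distribution as $1/x$. Hence
\begin{equation}\label{boole}
0\le-\int\chi\log(\pi\rho_n)\,dx-\Phi_n=\int\chi\log\Big(1+\frac{P_{n-1}^2}{P_n^2}\Big)dx\le2\pi\|\chi\|_\infty .
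\end{equation}
The lower bound for $\Phi_n$ follows from \eqref{boole} and $\log t\le t$. The same inequality gives $\int\chi\log(a_n^2p_n^2w)\,dx\le a_n^2\|\chi\|_\infty$, so $\Phi_n$ is bounded if $\int\chi\log w\,dx$ is finite.

Conversely, the weak upper semicontinuity of the entropy \cite[Section 5]{KS} says that $\int\chi\log w\,dx\ge\limsup\int\chi\log\rho_n\,dx$. By \eqref{boole}, the right-hand side is finite if $\Phi_n$ is bounded.
\end{proof}

\begin{lemma}\label{L6}
For every $M$ there is $L$, independent of $n$, such that
\begin{equation}\label{taylor}
\Phi_n(\xi+\eta)\le\Phi_n(\xi)+\nabla\Phi_n(\xi)\cdot\eta+\tfrac12L|\eta|^2
\end{equation}
whenever all $a_k\le M$ at both $\xi$ and $\xi+\eta$. Here $|\eta|$ is the Euclidean norm.
\end{lemma}

\begin{proof}
Let $X(t)$ be the matrix $J_n$ at $\xi+t\eta$, $0\le t\le1$. In an orthonormal eigenbasis of $X$, with eigenvalues $x_i$,
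\[
\frac{d^2}{dt^2}\tr V(X)=\sum_{i,j}\frac{V'(x_i)-V'(x_j)}{x_i-x_j}\,|\dot X_{ij}|^2+\tr\big(V'(X)\ddot X\big),
\]
where the quotient means $V''(x_i)$ for $i=j$. The squared Hilbert--Schmidt norm of $\dot X$ is at most $(1+2M^2)|\eta|^2$, and the trace norm of $\ddot X$ is at most $2M|\eta|^2$. The functions $V'$ and $V''$ are bounded on $\R$, and the last term of \eqref{Phi} is linear in $\xi$. So \eqref{taylor} holds with $L=(1+2M^2)\|V''\|_\infty+2M\|V'\|_\infty$.
\end{proof}

\begin{proposition}\label{P7}
If $\int\chi\log w\,dx>-\infty$, then $\sup_n|\nabla\Phi_n|<\infty$ at the coefficients of $\mu$, and $\sum_n\big(A_n(\chi)^2+B_n(\chi)^2\big)<\infty$.
\end{proposition}

\begin{proof}
The coordinates of $\gamma=\nabla\Phi_n$ are
\begin{equation}\label{grad}
V'(J_n)_{kk}\qquad\text{and}\qquad2\Big(a_kV'(J_n)_{k,k-1}-\int\chi\,dx\Big).
\end{equation}
They are bounded in modulus by a constant $C_0$. Take $M=e\sup a_k$ and $t=\min(1/C_0,1/L)$. By Lemmas \ref{L5} and \ref{L6},
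\[
-3\pi\|\chi\|_\infty\le\Phi_n(\xi-t\gamma)\le\Phi_n(\xi)-\tfrac12t|\gamma|^2 ,
\]
so $|\gamma|$ is bounded in $n$. For fixed $k$, polynomial approximation of $V'$ shows that the numbers \eqref{grad} tend to $B_k(\chi)$ and $2A_k(\chi)$ as $n\to\infty$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{An invariant quadratic form}

For $z=x+iy\notin\R$ let $G=(J-z)^{-1}$ and $q_n(z)=\int p_n(t)(t-z)^{-1}d\mu(t)$. Recall that $G_{jk}=p_jq_k$ for $j\le k$ and that $a_n(p_{n-1}q_n-p_nq_{n-1})=1$. For $n\ge1$ put
\[
\mathbf p_n=\begin{pmatrix}p_n\\a_np_{n-1}\end{pmatrix},\quad
\mathbf q_n=\begin{pmatrix}q_n\\a_nq_{n-1}\end{pmatrix},\quad
\mathbf T_n=\begin{pmatrix}(z-b_n)/a_{n+1}&-1/a_{n+1}\\a_{n+1}&0\end{pmatrix}.
\]
Then $\mathbf p_{n+1}=\mathbf T_n\mathbf p_n$, $\mathbf q_{n+1}=\mathbf T_n\mathbf q_n$ and $\det\mathbf T_n=1$. We define
\begin{equation}\label{F}
\mathbf F_n(z)=\mp i\begin{pmatrix}2a_n^2G_{n-1,n-1}&1-2a_nG_{n,n-1}\\1-2a_nG_{n,n-1}&2G_{nn}\end{pmatrix},\qquad\pm y>0 .
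\end{equation}
Since $2a_nG_{n,n-1}-1=a_n(p_{n-1}q_n+p_nq_{n-1})$, for $\mathbf u\in\C^2$ we have
\[
\mathbf u^T\mathbf F_n\mathbf u=\mp2i\det(\mathbf u,\mathbf p_n)\det(\mathbf u,\mathbf q_n).
\]
This factorization and \eqref{F} give the following properties:
\begin{enumerate}
\item[(F1)] $\mathbf F_n$ is analytic in $\C\setminus\R$, $\mathbf F_n(\overline z)=\overline{\mathbf F_n(z)}$, and $\mathbf F_n=\OO(1/|y|)$ on bounded sets, uniformly in $n$.
\item[(F2)] $\det\mathbf F_n=1$, \ $\mathbf T_n^T\mathbf F_{n+1}\mathbf T_n=\mathbf F_n$, \ and \ $\mathbf p_n^T\mathbf F_n\mathbf p_n=0$.
\item[(F3)] The jump $\mathbf D_n=\mathbf F_n(x+i0)-\mathbf F_n(x-i0)$, in the sense of distributions, is
\[
\mathbf D_n(\chi)=-2i\begin{pmatrix}a_n^2B_{n-1}(\chi)&-A_n(\chi)\\-A_n(\chi)&B_n(\chi)\end{pmatrix}.
\]
\end{enumerate}
For (F3) we used that $\int\chi(x)\big(G(x+iy)+G(x-iy)\big)dx\to V'(J)$ as $y\downarrow0$, by the spectral theorem.

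\subsection{Removal of the jump}

We need three standard facts about functions bounded by $M|y|^{-K}$.
\begin{enumerate}
\item[(i)] If such a function is analytic in a disc centered on $\R$, off the real diameter, and its distributional jump there is zero, then it is analytic in the whole disc \cite[Section 3.1]{Hor}.
\item[(ii)] If such a function $f$ is analytic in $|z|<2$, then $|f|\le C_KM$ in $|z|<1$. This follows from the area sub-mean value inequality for $\log|f|$, since $\log|y|$ is integrable.
\item[(iii)] If such a function $f$ is analytic in $\{|z|<\rho,\ y>0\}$ and continuous up to $(-\rho,\rho)$, then $|\int\chi f\,dx|\le C_{K,\chi}M$ for $\chi\in C_c^\infty(-\rho,\rho)$. This is Stokes' formula, applied to an extension of $\chi$ supported in $|z|<\rho$ whose $\overline\partial$-derivative is $\OO(|y|^K)$.
\end{enumerate}
In the rest of this subsection we assume that \eqref{l2} holds and that $[-\pi,\pi]\subset U$. All constants are independent of $n$.

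\begin{lemma}\label{L8}
We have $\inf a_n>0$. There are a nonnegative sequence $(\varepsilon_n)\in\ell^2$, an integer $K$, and symmetric matrices $\mathbf H_n(z)$, analytic and uniformly bounded in $|z|<1$ and real on $(-1,1)$, such that in this disc, for large $n$,
\begin{gather}
\mathbf H_n-\mathbf F_n=\OO(\varepsilon_n|y|^{-K}),\label{H1}\\
\det\mathbf H_n=1+\OO(\varepsilon_n),\qquad\mathbf T_n^T\mathbf H_{n+1}\mathbf T_n=\mathbf H_n+\OO(\varepsilon_n).\label{H2}
\end{gather}
\end{lemma}

\begin{proof}
By (F3), \eqref{l2} and the Banach--Steinhaus theorem, there is $k$ such that $\sum_n\|\mathbf D_n(\chi)\|^2\le C\|\chi\|_{C^k}^2$ for all smooth $\chi$ supported in $[-\pi,\pi]$. Fix $\chi_0\in C_c^\infty(-\pi,\pi)$ equal to $1$ on $[-3,3]$, and set
\[
\delta_n^2=\sum_{j\in\Z}(1+|j|)^{-2k-2}\,\|\mathbf D_n(\chi_0e^{ijx})\|^2 .
\]
Then $\sum\delta_n^2<\infty$. Expanding in a Fourier series and using the Cauchy--Schwarz inequality, we get $\|\mathbf D_n(\chi)\|\le C\delta_n\|\chi\|_{C^{k+1}}$ for $\chi\in C_c^\infty(-3,3)$.

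Take a real $\chi_1\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and define
\[
\mathbf E_n(z)=\frac1{2\pi i}\,\mathbf D_n\Big(\frac{\chi_1(\cdot)}{\cdot-z}\Big),\qquad\mathbf H_n=\mathbf F_n-\mathbf E_n .
\]
In $|z|<2$ we have $\mathbf E_n=\OO(\delta_n|y|^{-K})$ with $K=k+2$. The jump of $\mathbf E_n$ is $\chi_1\mathbf D_n$, so $\mathbf H_n$ is analytic in $|z|<2$ by (i). It is real on the diameter, because $\mathbf D_n/i$ is a real distribution.

By (F1) and (F2), $\mathbf H_n=\OO(|y|^{-K})$ and $\det\mathbf H_n-1=\OO(\delta_n|y|^{-2K})$. By (ii), $\mathbf H_n=\OO(1)$ and $\det\mathbf H_n=1+\OO(\delta_n)$ in $|z|<1$. In particular, the diagonal entries of the real symmetric matrix $\mathbf H_n(0)$ stay away from zero for large $n$. By construction $(\mathbf H_n)_{11}=a_n^2(\mathbf H_{n-1})_{22}$, and therefore $\inf a_n>0$.

Thus the $\mathbf T_n$ are uniformly bounded in $|z|<2$. With $\varepsilon_n=\delta_n+\delta_{n+1}$, (F2) gives
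\[
\mathbf T_n^T\mathbf H_{n+1}\mathbf T_n-\mathbf H_n=\mathbf E_n-\mathbf T_n^T\mathbf E_{n+1}\mathbf T_n=\OO(\varepsilon_n|y|^{-K}).
\]
The left-hand side is analytic in $|z|<2$, so (ii) yields \eqref{H2}.
\end{proof}

The error in \eqref{H2} is only square summable. The next proposition shows that its first-order effect disappears after integration in $x$.

\begin{proposition}\label{P9}
There is $\rho>0$ such that $\sup_n\Phi_n<\infty$ for every $0\le\chi\in C_c^\infty(-\rho,\rho)$.
\end{proposition}

\begin{proof}
Let $n$ be large. By \eqref{H2}, the matrices $\mathbf H_n(x)$, $-1<x<1$, are uniformly definite and all have the same sign. Changing the signs of all $\mathbf H_n$ and $\mathbf F_n$ if necessary, which preserves (F2), we take them to be positive. Then
\begin{equation}\label{Q}
Q_n(x):=\mathbf p_n^T\mathbf H_n\mathbf p_n\ge c\,p_n(x)^2,\qquad Q_n(x)>0 .
\end{equation}
Write $h_{ij}$ for the entries of $\mathbf H_n$, and factor its quadratic form:
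\[
\mathbf u^T\mathbf H_n\mathbf u=h_{11}\,\ell_+(\mathbf u)\,\ell_-(\mathbf u),\qquad
\ell_\pm(\mathbf u)=u_1-\zeta_\pm u_2,\qquad
\zeta_\pm=\frac{-h_{12}\pm i\sqrt{\det\mathbf H_n}}{h_{11}} .
\]
By Cauchy's estimates there is $\rho>0$, independent of $n$, such that in $|z|<\rho$ the functions $1/h_{11}$ and $\zeta_\pm$ are analytic and uniformly bounded, and $\pm\Im\zeta_\pm\ge c>0$. By \eqref{H2},
\[
\mathbf u^T\mathbf T_n^T\mathbf H_{n+1}\mathbf T_n\mathbf u=h_{11}\big((1+d_n)\ell_+\ell_-+e_n\ell_+^2+e_n^*\ell_-^2\big),
\]
where $d_n,e_n,e_n^*$ are analytic and $\OO(\varepsilon_n)$ in $|z|<\rho$. On the real axis $d_n$ is real and $e_n^*=\overline e_n$. Comparing determinants, we find
\[
\det\mathbf H_{n+1}/\det\mathbf H_n=(1+d_n)^2-4e_ne_n^* .
\]
Put $\beta_n=\ell_+(\mathbf p_n)/\ell_-(\mathbf p_n)$. On $(-\rho,\rho)$ we have $|\beta_n|=1$ and $Q_{n+1}/Q_n=1+d_n+2\Re(e_n\beta_n)$. Consequently
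\begin{equation}\label{step}
\log\frac{Q_{n+1}}{\sqrt{\det\mathbf H_{n+1}}}-\log\frac{Q_n}{\sqrt{\det\mathbf H_n}}=2\Re(e_n\beta_n)+\OO(\varepsilon_n^2).
\end{equation}

The ratio $p_n/(a_np_{n-1})$ has positive imaginary part for $y>0$, while $\zeta_-$ is bounded and $\Im\zeta_-\le-c$. Hence $|\ell_-(\mathbf p_n)|\ge c'\|\mathbf p_n\|$ for $|z|<\rho$, $y\ge0$. So $\beta_n$ is analytic in the upper half of the disc and continuous up to the diameter. By the last identity in (F2) and by \eqref{H1},
\[
\beta_n=\frac{\mathbf p_n^T(\mathbf H_n-\mathbf F_n)\mathbf p_n}{h_{11}\,\ell_-(\mathbf p_n)^2}=\OO(\varepsilon_ny^{-K}),\qquad y>0 .
\]
Now (iii) gives $\int\chi e_n\beta_n\,dx=\OO(\varepsilon_n^2)$. We integrate \eqref{step} against $\chi$ and sum over $n$, to conclude that $\int\chi\log Q_n\,dx$ is bounded. By \eqref{Q}, $\Phi_n$ is bounded above.
\end{proof}

\subsection{A conformal invariant of the Schur algorithm}

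Let $g$ be as in Theorem \ref{T3}, and let $f$ be an analytic map of the unit disc into itself. For $i\in\Z$ and $k,N\ge1$ we put
\[
\widehat f(k,i)=\int\overline g\,z^{-i}f^k\,d\lambda,\quad
t_N(f)=\sum_{k\ge1}\frac1k\sum_{i=1}^N|\widehat f(k,i)|^2,\quad
s(f)=\sum_{k\ge1}\frac1k\sum_{i=1-k}^0|\widehat f(k,i)|^2 .
\]
We also put $t_0=0$ and $t=\sup_Nt_N$. The value $+\infty$ is allowed.

\begin{lemma}\label{L10}
For every automorphism $\varphi$ of the disc, $t_N(\varphi\circ f)=t_N(f)$. Moreover,
\begin{equation}\label{shift}
t(zf)=s(f)+t(f),\qquad t_N(zf)\le s(f)+t_{N-1}(f).
\end{equation}
\end{lemma}

\begin{proof}
Fix $i\ge1$. For $\psi(\zeta)=\sum\psi_k\zeta^k$ analytic in a neighborhood of the closed disc, put $\Lambda_f(\psi)=\int\overline g\,z^{-i}\,\psi(f)\,d\lambda$. Since $g$ is analytic and $i\ge1$, this functional annihilates constants. Thus $\Lambda_f(\psi)=\sum_{k\ge1}\psi_k\widehat f(k,i)$, and by duality
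\[
\sum_{k\ge1}\frac1k|\widehat f(k,i)|^2=\sup\Big\{|\Lambda_f(\psi)|^2:\ \sum_{k\ge1}k|\psi_k|^2=\frac1\pi\iint_{|\zeta|<1}|\psi'|^2\le1\Big\}.
\]
The map $\psi\mapsto\psi\circ\varphi$ is a bijection of the set of competitors, because the Dirichlet integral is conformally invariant. As $\Lambda_{\varphi\circ f}(\psi)=\Lambda_f(\psi\circ\varphi)$, the first assertion follows by summing over $i$. Both relations \eqref{shift} follow from $\widehat{zf}(k,i)=\widehat f(k,i-k)$ and $k\ge1$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $\log w\in L^1_{\rm loc}(U)$. Every function in $C_c^\infty(U)$ is a linear combination of nonnegative ones, and \eqref{freud} is linear in $\chi$. So \eqref{l2} follows from Proposition \ref{P7}.

Conversely, assume \eqref{l2} and take $x_0\in U$. An increasing affine change of the variable, applied to both $\mu$ and $\chi$, only multiplies $A_n$ and $B_n$ by constants. We may therefore assume that $x_0=0$ and $[-\pi,\pi]\subset U$. By Proposition \ref{P9} and Lemma \ref{L5}, $\int\chi\log w\,dx>-\infty$ for some smooth $\chi\ge0$ with $\chi(0)>0$. Since $\log^+w\le w$, the function $\log w$ is integrable near $x_0$. \qed

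\section{Proof of Theorem \ref{T2}}

(a) By symmetry it suffices to prove one implication. Let $\chi\not\equiv0$ and $\int\chi\log w\,dx>-\infty$. By Proposition \ref{P7}, $A_n(\chi)\to0$, whence $\liminf a_n\ge\|V'\|_\infty^{-1}\int\chi\,dx>0$. Therefore $(\log\widetilde a_n-\log a_n)\in\ell^2$. Apply \eqref{taylor} with $\xi$ and $\xi+\eta$ given by the coefficients of $\mu$ and $\widetilde\mu$. By Lemma \ref{L5} and Proposition \ref{P7}, the three terms on the right are bounded in $n$. Lemma \ref{L5} then gives $\int\chi\log\widetilde w\,dx>-\infty$.

\medskip
(b) We use widely spaced bumps, as in Pearson's construction \cite{Pearson}. The bumps are arranged periodically, so that their effects cancel, and the perturbation spoils the cancellation.

For $a_n=\frac12$ and $x=\cos\theta$, $0<\theta<\pi$, one step of the recurrence is given by $\mathbf M(2x-2b_n)$, where
\[
\mathbf M(e)=\begin{pmatrix}e&-1\\1&0\end{pmatrix},\qquad
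\mathbf M(e-\eta)=\mathbf N_\eta\mathbf M(e),\qquad
\mathbf N_\eta=\begin{pmatrix}1&-\eta\\0&1\end{pmatrix}.
\]
Products of consecutive steps are called transfer matrices. We use two known facts. First, $w>0$ a.e.\ on the set where the transfer matrices are bounded \cite{SimonBdd}. Second, for any fixed sequence of intervals of indices, the norms of the transfer matrices across these intervals have a finite lower limit a.e.\ on $\{w>0\}$ \cite[Theorem 1.2]{LS}.

We write all matrices in a real basis, depending smoothly on $\theta$, in which $\mathbf M(2\cos\theta)$ is the rotation $\mathbf R_\theta$. Constants may depend on $\theta$, and measures of sets of angles are normalized. Since $2\cos\theta-\tau/L=2\cos\theta'$ with $\theta'=\theta+\tau/(2L\sin\theta)+\OO(L^{-2})$, we have
\begin{equation}\label{phase}
\mathbf M(2\cos\theta-\tau/L)^L=\mathbf R_{L\theta+\tau/(2\sin\theta)}+\OO(1/L),\qquad0\le\tau\le1,\quad L\to\infty .
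\end{equation}

Split the indices into consecutive blocks, the $k$-th consisting of $M_k$ cells of length $L_k$. In this block put $2b_n=\eta_k=8^{-k}$ at the last index of each cell, and $b_n=0$ elsewhere. Put $2c_n=\tau_{k,j}/L_k$ on the whole $j$-th cell. We now choose $\tau_{k,j}\in[0,1]$, $M_k$ and $L_k$.

Fix $k$, $\theta$ and an angle $\phi$. Consider the matrices $\mathbf N_{\eta_k}\mathbf R_{\phi+\tau_j/(2\sin\theta)}$, where the $\tau_j$ are independent and uniformly distributed in $[0,1]$. The group generated by their possible values contains all rotations, and hence $\mathbf N_{\eta_k}$. It is thus unbounded and preserves no finite set of lines. By Furstenberg's theorem \cite{Fur}, the norm of the product of the first $M$ of them tends to infinity almost surely.

By Fubini's theorem we can fix values $\tau_j=\tau_{k,j}$ for which this happens at almost every $(\theta,\phi)$. Choose $M_k$ so that the norm of the product exceeds $k+1$ on an open set of pairs $(\theta,\phi)$ of measure greater than $1-2^{-k}$.

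As $L\to\infty$, the distribution of $(\theta,L\theta\bmod2\pi)$ tends weakly to the uniform one. Together with \eqref{phase}, this allows us to choose $L_k$ so that the transfer matrix for $b+c$ across the $k$-th block has norm greater than $k$, except for a set of $\theta$ of measure at most $2^{1-k}$. We also require $M_kL_k^{-1/k}\le2^{-k}$.

Then $\sum|c_n|^p\le\sum M_kL_k^{1-p}<\infty$ for every $p>1$. By the Borel--Cantelli lemma, the norms of the block transfer matrices for $b+c$ tend to infinity for a.e.\ $\theta$. The essential spectrum is $[-1,1]$, so by the second fact the perturbed measure is singular.

For the unperturbed coefficients, each cell of the $k$-th block contributes the same matrix $\mathbf X=\mathbf N_{\eta_k}\mathbf R_{L_k\theta}$. For a.e.\ $\theta$ we have $|\sin L_k\theta|\ge2^{-k}$ for all large $k$. For these $k$ write $\tr\mathbf X=2\cos\psi$, with $\sin\psi$ of the same sign as $\sin L_k\theta$. Then
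\[
\mathbf X=\cos\psi\,\mathbf I+\sin\psi\,\mathbf Y,\qquad\mathbf Y^2=-\mathbf I,\qquad
\mathbf Y=\mathbf R_{\pi/2}+\OO\big(\eta_k/\sin^2L_k\theta\big).
\]
Hence $\mathbf X^j=\cos j\psi\,\mathbf I+\sin j\psi\,\mathbf Y$ has norm $1+\OO(2^{-k})$, uniformly in $j$. An incomplete cell contributes a rotation. So the transfer matrices are bounded for a.e.\ $\theta$, and $w>0$ a.e.\ on $[-1,1]$. \qed

\section{Proof of Theorem \ref{T3} and Corollary \ref{C4}}

\subsection{The sum rule}

Expanding the logarithm and using Parseval's identity, we get
\[
-\int|g|^2\log(1-|f_0|^2)\,d\lambda=\sum_{k\ge1}\frac1k\int|\overline g\,(zf_0)^k|^2d\lambda
=t(zf_0)+\sum_{k\ge1}\frac1k\sum_{i\le0}|\widehat{zf_0}(k,i)|^2 .
\]
By \eqref{schur}, it follows that $-\int|g|^2\log v\,d\lambda=R+t(zf_0)$, where
\begin{equation}\label{R}
R=\int|g|^2\log|1-zf_0|^2\,d\lambda+\sum_{k\ge1}\frac1k\sum_{i\le0}|\widehat{zf_0}(k,i)|^2 .
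\end{equation}
The integral is finite because $g$ is bounded and $1-zf_0$ is a nonzero bounded analytic function. The coefficients $g_0,\dots,g_{k-1}$ do not contribute to $\widehat{zf_0}(k,i)$ for $i\le0$. Since $|f_0|\le1$, the inner sum in \eqref{R} is therefore at most $\sum_{j\ge k}|g_j|^2$. Our hypothesis on $g$ shows that $R$ is finite.

By \eqref{schur}, $f_n$ is the composition of $zf_{n+1}$ with an automorphism of the disc. Lemma \ref{L10} gives
\[
t(zf_n)=s(f_n)+t(zf_{n+1}),\qquad t_N(zf_n)\le s(f_n)+t_{N-1}(zf_{n+1}).
\]
Iterating both relations, we obtain
\[
t_N(zf_0)\le\sum_{n=0}^{N-1}s(f_n)\le t(zf_0).
\]
Letting $N\to\infty$ yields $t(zf_0)=\sum_ns(f_n)$. This is \eqref{sos}, since $C_{k,j}(n)=\widehat{f_n}(k,-j)$.

Let now $g$ be a polynomial of degree $d$, so that $C_{k,j}=0$ for $j>d$. The necessity of \eqref{gem} is clear from \eqref{sos}. Conversely, assume \eqref{gem}. The sequences $C_{d+1,j}$, $0\le j\le d$, are obtained from $[z^i]f_n^{d+1}$, $0\le i\le d$, by an invertible triangular matrix. Hence $\kappa_n=\max_{i\le d}|[z^i]f_n^{d+1}|$ belongs to $\ell^2$. In particular $\alpha_n\to0$, and by the Schwarz--Pick lemma there is $r<1$ with $|f_n|\le r$ on $|z|\le\frac12$ for all $n$. Writing $f_n^k=f_n^{d+1}f_n^{k-d-1}$ and using Cauchy's estimates, we get $|C_{k,j}(n)|\le C\kappa_nr^{k-d-1}$ for $k>d+1$. So the series in \eqref{sos} converges. \qed

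\subsection{One singular point}

If $g$ has degree $d$ and $h(z)=\sum\overline g_iz^{d-i}$, then
\begin{equation}\label{rec}
C_{k,j}(n)=[z^{d-j}]\big(hf_n^k\big),\qquad f_n-zf_{n+1}=\alpha_n-\overline\alpha_nzf_nf_{n+1},
\end{equation}
the second identity being \eqref{schur}. To prove Corollary \ref{C4}(a) we may rotate the measure so that $\theta_1=0$. Then $d=m\ge1$ and $h=(1-z)^m$. Put $\Delta=S-1$.

We write polynomials in $\alpha_n,\alpha_{n+1},\dots$ and their conjugates in the variables $\Delta^i\alpha_n$ and $\Delta^i\overline\alpha_n$, and give these variables the weight $i+1$. The operator $\Delta$ raises the weight of each monomial by at least one. With $u=1/(1-z)$, \eqref{rec} becomes
\[
f_n=u\alpha_n+(u-1)\big(\Delta f_n-\overline\alpha_nf_n(f_n+\Delta f_n)\big).
\]
By induction on $l$, the part of weight $l$ of the power series $f_n$ is a polynomial in $u$ of degree at most $l$, divisible by $u$. The part of weight $l$ of $f_n^k$ then has degree at most $l$ and is divisible by $u^k$. If $l\le m$, its product with $h=u^{-m}$ is a polynomial in $z$ of degree at most $m-k$. Hence, for $j<k$, \emph{every monomial of $C_{k,j}$ has weight at least $m+1$}.

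Since $C_{m+1,m}(n)=\alpha_n^{m+1}$, both sides of the asserted equivalence imply $\alpha\in\ell^{2m+2}$, which we now assume. Let $\alpha^N$ be the sequence on $\Z$ equal to $\alpha$ on $[0,N]$ and to zero elsewhere, and put $X_N=\|\Delta^m\alpha^N\|_2$. The discrete Gagliardo--Nirenberg inequality, used for this problem in \cite{BSZ}, states that
\[
\|\Delta^i\alpha^N\|_{(2m+2)/(i+1)}\le C\,X_N^{i/m}\,\|\alpha^N\|_{2m+2}^{1-i/m},\qquad0\le i\le m .
\]
Consider a monomial in $\alpha^N$ of weight at least $m+1$ with $r\ge2$ factors. All factors are bounded, and $\Delta$ is bounded on every $\ell^p$. When applying H\"older's inequality we may therefore discard factors and differences until the weight is exactly $m+1$, keeping $r\ge2$. The $\ell^2$ norm of the monomial is thus at most $CX_N^{(m+1-r)/m}\le C(1+X_N)^{1-1/m}$.

If $\Delta^m\alpha\in\ell^2$, then $X_N$ is bounded and \eqref{gem} follows. Conversely, let $C_{1,0}\in\ell^2$. The linear part of $C_{1,0}$ is $\Delta^m\alpha$, and the truncation introduces only a bounded number of bounded new terms. Hence $X_N\le C+C(1+X_N)^{1-1/m}$. So $X_N$ is bounded and $\Delta^m\alpha\in\ell^2$. \qed

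\subsection{Two singular points}

For Corollary \ref{C4}(b) put $\zeta_j=e^{-i\theta_j}$, so that $d=6$ and $h=(1-\zeta_1z)^3(1-\zeta_2z)^3$. Put also $\omega_1=\zeta_1^2/\zeta_2$ and $\omega_2=\zeta_2^2/\zeta_1$. These four frequencies are distinct.

First take $\alpha_n=\epsilon(\zeta_1^n+\zeta_2^n)$ with a small constant $\epsilon>0$. By \eqref{rec}, $f_n=\epsilon f_n^{(1)}+\epsilon^3f_n^{(3)}+\OO(\epsilon^5)$ coefficientwise, where
\[
f_n^{(1)}=\sum_a\frac{\zeta_a^n}{1-\zeta_az},\qquad
f_n^{(3)}=-\sum_{a,b,c}\frac{(\zeta_a\zeta_b/\zeta_c)^n\,\zeta_bz}{(1-\zeta_az)(1-\zeta_bz)(1-\zeta_a\zeta_bz/\zeta_c)},
\]
and the indices run over $\{1,2\}$. For $k\le3$, $h\,(f_n^{(1)})^k$ is a polynomial of degree at most $6-k$, so it does not contribute to $C_{k,j}$. Neither do the terms of $f_n^{(3)}$ with $c\in\{a,b\}$. Each of the two remaining terms, multiplied by $h$, has the form $\omega_a^n\pi_a(z)/(1-\omega_az)$, where $\pi_a$ is a polynomial of degree $5$ with $\pi_a(1/\omega_a)\ne0$. Therefore
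\[
C_{1,0}(n)=\epsilon^3(\gamma_1\omega_1^n+\gamma_2\omega_2^n)+\OO(\epsilon^5),\qquad\gamma_1\gamma_2\ne0,
\]
and all the other sequences in \eqref{gem} are $\OO(\epsilon^4)$.

Now replace $\epsilon$ by $\epsilon_n=(n+n_0)^{-1/6}$, with $n_0$ large. These formulas remain valid up to $\OO(n^{-7/6})$. Since $(\epsilon_n^4)\in\ell^2$ and $(\epsilon_n^3)\notin\ell^2$, condition \eqref{luk} holds while $C_{1,0}\notin\ell^2$. So \eqref{HO} fails.

Finally, subtract from this sequence the correction
\[
\epsilon_n^3\sum_{a=1}^2\frac{\gamma_a\,\omega_a^n}{(\omega_a-\zeta_1)^3(\omega_a-\zeta_2)^3}.
\]
The linear part of $C_{1,0}$ is $(S-\zeta_1)^3(S-\zeta_2)^3\alpha$, so the correction cancels the leading term of $C_{1,0}$. It changes all nonlinear terms by $\OO(\epsilon_n^4)$. Hence the corrected sequence satisfies \eqref{gem}, and so \eqref{HO}. But now $(S-\zeta_1)^3(S-\zeta_2)^3\alpha\notin\ell^2$, and \eqref{luk} fails. \qed

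\begin{thebibliography}{99}\small

\bibitem{BSZ} J.~Breuer, B.~Simon, O.~Zeitouni, Large deviations and the Lukic conjecture, Duke Math. J. 167 (2018) 2857--2902.

\bibitem{DK} P.~Deift, R.~Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, Comm. Math. Phys. 203 (1999) 341--347.

\bibitem{Den} S.~A. Denisov, On a conjecture by Y.~Last, J. Approx. Theory 158 (2009) 194--213.

\bibitem{FMS} A.~Foulqui\'e Moreno, A.~Mart\'{\i}nez-Finkelshtein, V.~L. Sousa, On a conjecture of A.~Magnus concerning the asymptotic behavior of the recurrence coefficients of the generalized Jacobi polynomials, arXiv:0905.2753.

\bibitem{Fur} H.~Furstenberg, Noncommuting random products, Trans. Amer. Math. Soc. 108 (1963) 377--428.

\bibitem{GZ} L.~Golinskii, A.~Zlato\v{s}, Coefficients of orthogonal polynomials on the unit circle and higher-order Szeg\H{o} theorems, Constr. Approx. 26 (2007) 361--382.

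\bibitem{Hor} L.~H\"ormander, The Analysis of Linear Partial Differential Operators I, 2nd ed., Springer, Berlin, 1990.

\bibitem{Killip} R.~Killip, Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum, Int. Math. Res. Not. (38) (2002) 2029--2061.

\bibitem{KS} R.~Killip, B.~Simon, Sum rules for Jacobi matrices and their applications to spectral theory, Ann. of Math. 158 (2003) 253--321.

\bibitem{KLS} A.~Kiselev, Y.~Last, B.~Simon, Stability of singular spectral types under decaying perturbations, J. Funct. Anal. 198 (2003) 1--27.

\bibitem{LS} Y.~Last, B.~Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Invent. Math. 135 (1999) 329--367.

\bibitem{Lukic} M.~Lukic, On a conjecture for higher-order Szeg\H{o} theorems, Constr. Approx. 38 (2013) 161--169.

\bibitem{Lukic2} M.~Lukic, On higher-order Szeg\H{o} theorems with a single critical point of arbitrary order, Constr. Approx. 44 (2016) 283--296.

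\bibitem{Magnus} A.~P. Magnus, Asymptotics for the simplest generalized Jacobi polynomials recurrence coefficients from Freud's equations: numerical explorations, Ann. Numer. Math. 2 (1995) 311--325.

\bibitem{MNT} A.~M\'at\'e, P.~Nevai, V.~Totik, Strong and weak convergence of orthogonal polynomials, Amer. J. Math. 109 (1987) 239--281.

\bibitem{NPVY} F.~Nazarov, F.~Peherstorfer, A.~Volberg, P.~Yuditskii, On generalized sum rules for Jacobi matrices, Int. Math. Res. Not. (3) (2005) 155--186.

\bibitem{Pearson} D.~B. Pearson, Singular continuous measures in scattering theory, Comm. Math. Phys. 60 (1978) 13--36.

\bibitem{Piao} D.~Piao, A complete proof of the Simon--Lukic conjecture for higher-order Szeg\H{o} theorems, arXiv:2601.12332.

\bibitem{Remling} C.~Remling, The absolutely continuous spectrum of Jacobi matrices, Ann. of Math. 174 (2011) 125--171.

\bibitem{SimonBdd} B.~Simon, Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schr\"odinger operators, Proc. Amer. Math. Soc. 124 (1996) 3361--3369.

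\bibitem{OPUC} B.~Simon, Orthogonal Polynomials on the Unit Circle, Parts 1 and 2, Amer. Math. Soc., Providence, RI, 2005.

\bibitem{SimonExp} B.~Simon, Orthogonal polynomials with exponentially decaying recursion coefficients, in: Probability and Mathematical Physics, CRM Proc. Lecture Notes 42, Amer. Math. Soc., 2007, pp.~453--463.

\bibitem{SZ} B.~Simon, A.~Zlato\v{s}, Higher-order Szeg\H{o} theorems with two singular points, J. Approx. Theory 134 (2005) 114--129.

\bibitem{Yan} J.~Yan, An algebra model for the higher-order sum rules, Constr. Approx. 48 (2018) 453--471.

\bibitem{Yud} P.~Yuditskii, Killip--Simon problem and Jacobi flow on GMP matrices, Adv. Math. 323 (2018) 811--865.

\end{thebibliography}
\end{document}
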